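\documentclass{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fl}{Fl}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\bA}{\mathbb A}
\newcommand{\bL}{\mathbb L}
\newcommand{\bW}{\mathbb W}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Affine Springer fibers and change of the local field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Affine Springer fibers are best understood over fields of power series, while the orbital integrals they compute are wanted above all over $p$-adic fields. Let $G$ be a split reductive group with Lie algebra $\mathfrak g$ and Weyl group $W$. Let $\cO$ be a complete discrete valuation ring with uniformizer $\epsilon$, fraction field $F$, and perfect residue field $k$ of characteristic $p$. An element $u\in\mathfrak g(\cO)$ has the affine Springer fiber \cite{KL}
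\[
X^u=\{g\in G(F)/G(\cO):\Ad(g)^{-1}u\in\mathfrak g(\cO)\}.
\]
This is an increasing union of projective varieties over $k$. When $F$ has characteristic $0$ one must pass to perfections, and the statement is due to Zhu \cite{Zhu} and Bhatt--Scholze \cite{BS}.

Goresky, Kottwitz and MacPherson \cite{GKM} attach to a regular semisimple $u$ its root valuation datum. This is the $W$-orbit of a pair $(w,r)$, where $w$ describes the Galois action on the eigenvalues of $u$ and $r$ lists the valuations of the roots. They expect the datum to govern the cohomology of $X^u$, and Chen \cite{Chen} treats this question for $GL_n$ over $\mathbb C$. The datum makes no reference to $\cO$. So one may ask whether the cohomology of $X^u$ can tell $\mathbb Q_p$ from $\mathbb F_p((\epsilon))$ at all. The question matters because the strongest tools in the subject, such as the Hitchin fibration \cite{Ngo} and Hodge theory, exist only in equal characteristic.

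For numbers of points the answer is known. Waldspurger \cite{Wal} showed that for large $p$ orbital integrals can be transferred from one field to the other, and Cluckers and Loeser \cite{CL} (see also \cite{CHL}) proved a transfer principle for all definable integrals. This is how Ng\^o's theorem reaches $p$-adic fields. However, counting points determines only the alternating sum of the cohomology groups. On the geometric side, Chi \cite{Chi} extended the dimension formula to mixed characteristic, and Nissan and Varshavsky \cite{NV} extended the root valuation strata and affine Springer theory. Bartling and Ito \cite{BI} compare affine Springer fibers over close local fields, the required closeness depending on the element. As far as we know, the individual cohomology groups have not been compared for a fixed pair of fields and all $u$.

For $G=SL_2$ the comparison can be made by hand. The fiber is cut into affine spaces whose dimensions depend only on $\val\det u$, and these determine the cohomology. In general there is no such paving. Even if one matches the pieces of two stratifications, one still has to match the connecting maps between their cohomology groups.

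Our first result, Theorem \ref{thm.asf}, answers the question for all $p$ outside a finite set that depends only on $G$. Let $\cO'$ be any other such ring with residue field $k$, for example $k[[\epsilon]]$. Then every $u\in\mathfrak g(\cO)$ has a companion $u'\in\mathfrak g(\cO')$ for which there is a Galois equivariant isomorphism of rings
\[
H^*(X^u_{\bar k},\bZ_\ell)\cong H^*(X^{u'}_{\bar k},\bZ_\ell).
\]
When $k=\overline{\mathbb F}_p$, this ring is also the cohomology ring of a complex affine Springer fiber, and the three elements can be taken to have the same root valuation datum. Thus Betti numbers, torsion, cup products and Frobenius eigenvalues pass between equal and mixed characteristic. The theorem holds also in affine flag varieties, and with $\mathfrak g$ replaced by any representation of $G$.

We deduce it from our second result, Theorem \ref{thm.main}, which is a transfer principle for cohomology. It applies to every locally closed subset of $(\cO/\epsilon^n)^m$ defined by conditions on the valuations and leading coefficients of finitely many polynomials, which may depend on parameters. By Pas's quantifier elimination \cite{Pas}, these are the conditions from which all definable sets are built. The excluded primes do not depend on $n$, on the conditions, or on the values of the parameters. A special case is Corollary \ref{cor.jets}: for a separated scheme $X$ of finite type over $\bZ$, almost all $p$, and all $n$, the varieties whose points are
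\[
X(\bW_n(\overline{\mathbb F}_p)),\qquad X(\overline{\mathbb F}_p[\epsilon]/\epsilon^n),\qquad X(\mathbb C[\epsilon]/\epsilon^n)
\]
have the same compactly supported $\ell$-adic cohomology, however singular $X$ may be. Here $\bW_n$ denotes truncated Witt vectors.

The idea of the proof is to join $\cO$ to $\cO'$ by a family of rings over the affine line, and to carry out the cutting and pasting of motivic integration over the whole line at once. Each piece contributes a constant sheaf. An extension of constant $\ell$-adic sheaves on the affine line is again constant, so the connecting maps take care of themselves.

The ingredients have the following origins. The family joining $\bW(k)$ to $k[[\epsilon]]$ is due to Bando \cite{Ban}, who used it to compare Satake categories and affine Hecke categories. The use of toroidalization \cite{ADK} to compare local fields is due to Denef \cite{Den}. Lemma \ref{lem.change} is a version for sheaves of the change of variables lemma of Denef and Loeser \cite{DL}, and begins with the form of Hensel's lemma used in \cite[\S10]{GKM}.

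The method has limits. The excluded primes, and the polynomials that define companions, come from toroidalization and are not explicit. We do not show that the root valuation datum alone determines the cohomology. Unlike \cite{CL}, we do not allow additive characters of $F$.

\section{Basic notation and definition of $\cO(R)$}

\subsection{Digits and leading terms}
Throughout, $k$ is a perfect field of characteristic $p$, and $\Lambda$ is one of $\bZ/\ell^a$, $\bZ_\ell$, $\mathbb Q_\ell$, with $\ell\ne p$. A \emph{valuation ring over $k$} is a complete discrete valuation ring $\cO$ with residue field $k$, together with a uniformizer $\epsilon$. Each $a\in\cO$ is uniquely a sum $\sum[a_i]\epsilon^i$, where the brackets denote Teichm\"uller representatives. We call the $a_i$ the \emph{digits} of $a$. The \emph{leading term} of $a\neq 0$ is the pair $(i,a_i)$ with $i=\val a$. The leading term of $0$ is $\infty$.

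\subsection{Two kinds of families}
We work over a base $S=\Spec R_0$ in one of two situations.
\begin{enumerate}
\item[(A)] $R_0=k[s^{1/p^\infty}]$, and an element $\theta\in\bW(R_0)[[\epsilon]]$ is given. A \emph{test algebra} is a perfect $R_0$-algebra $R$, and
\[
\cO(R)=\bW(R)[[\epsilon]]/(p-\epsilon\theta).
\]
\item[(B)] $k=\overline{\mathbb F}_p$ and $R_0=\bW(k)$. A \emph{test algebra} is any $R_0$-algebra $R$, and $\cO(R)=R[[\epsilon]]$. We put $[a]=a$.
\end{enumerate}
In both cases we write $F(R)=\cO(R)[1/\epsilon]$.

\begin{lemma}\label{lem.ring}
The ring $\cO(R)$ is $\epsilon$-adically complete, $\epsilon$ is not a zero divisor in it, and $\cO(R)/\epsilon=R$. Each element is uniquely $\sum[a_i]\epsilon^i$ with $a_i\in R$. Any two valuation rings over $k$ are the fibers at $s=0$ and $s=1$ of a family of kind \textup{(A)}.
\end{lemma}
\begin{proof}
Only (A) needs proof. If $\epsilon f=(p-\epsilon\theta)g$ in $\bW(R)[[\epsilon]]$, then $pg(0)=0$, so $\epsilon$ divides $g$ and $p-\epsilon\theta$ divides $f$. Hence $\epsilon$ is not a zero divisor. Every $f$ can be written as $[a_0]+(p-\epsilon\theta)b+\epsilon f_1$, and iteration gives the expansion. Uniqueness follows by reducing modulo $\epsilon$ and dividing by $\epsilon$ repeatedly. Completeness is then clear.

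Given $\cO$ and $\cO'$, write $p=\epsilon\sum[c_i]\epsilon^i$ in $\cO$, define $c_i'$ in the same way, and take $\theta=\sum[(1-s)c_i+sc_i']\epsilon^i$. The natural maps from the two fibers to $\cO$ and $\cO'$ preserve digits, so they are bijective.
\end{proof}

\subsection{Greenberg's functor}
For an affine scheme $P$ of finite presentation over $\cO(R_0)$, define functors on test algebras by
\[
P_n(R)=P(\cO(R)/\epsilon^n),\qquad P_\infty(R)=P(\cO(R)).
\]
For the affine line we write $\bL_n$ and $\bL_\infty$. Digits identify $\bL_n$ with $\bA^n_S$, so all these functors are affine $S$-schemes. In case (A) schemes over $S$ are understood to be perfect, which does not affect \'etale cohomology. If $P$ is \'etale over $\bA^m$, Hensel's lemma gives
\begin{equation}\label{eq.triv}
P_n\cong P_1\times\bA^{m(n-1)}.
\end{equation}

As in \cite{GKM}, a subset of $\bL_\infty^m$ is \emph{$n$-admissible} if it is the preimage of a subset of $\bL_n^m$. Padding with zero digits gives a section $\sigma$ of the truncation map. Hence an $n$-admissible set is open, closed or locally closed exactly when its image in $\bL_n^m$ is. The projection to $S$ from any of these schemes is denoted by $\pi$.

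\subsection{Constant sheaves}
A constructible $\Lambda$-sheaf on $S$ is called \emph{constant} if it is pulled back from $\Spec k$ in case (A), and if it is lisse in case (B). The stalks of a constant sheaf at $s=0$ and $s=1$ are canonically isomorphic Galois modules in case (A). Its special and geometric generic stalks are canonically isomorphic in case (B).

\begin{lemma}\label{lem.const}
Constant sheaves are stable under Tate twists, kernels, cokernels and extensions. Consequently, suppose that $Z\to S$ has a finite filtration by closed subsets, and that all $R^i\pi_!\cF$ are constant for each successive difference. Then they are constant for $Z$.
\end{lemma}
\begin{proof}
Case (B) is clear. In case (A), a sheaf comes from $\Spec k$ exactly when it becomes constant over $\bar k$, and only extensions need comment. An extension of constant sheaves on $\bA^1_{\bar k}$ is lisse, with abelian pro-$\ell$ monodromy group. This group is trivial because $H^1(\bA^1_{\bar k},\bZ/\ell)=0$. The last assertion follows from the long exact sequences.
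\end{proof}

\section{The transfer theorem}

\subsection{Sheaves of leading term type}
Fix polynomials
\[
f_1,\dots,f_r\in\bZ[x_1,\dots,x_m,y_1,\dots,y_d].
\]
We regard the $y_i$ as parameters. Digits identify $(\cO/\epsilon^n)^r$ with the points of $\bA^{nr}$, whatever $\cO$ may be. This affine space is partitioned according to the valuations, truncated at $n$, of the $r$ entries. Each part maps to a torus by taking the first non-zero digit of each non-zero entry.

A constructible sheaf $\cG$ on $\bA^{nr}_k$ is of \emph{leading term type} if its restriction to each part is pulled back from that torus. A locally closed subset $C\subset\bA^{nr}$ is of \emph{valuation type} if it is a union of parts. Such a set is defined over $\bZ$, and the extension by zero of $\Lambda_C$ is of leading term type.

A point $y\in\cO(R_0)^d$ gives a morphism $f_y:\bL_n^m\to\bA^{nr}$, sending $x$ to the digits of the $f_j(x,y)$. The same notation is used for a single valuation ring. We call $y$ \emph{steady} if the following two conditions hold.
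\begin{enumerate}
\item The sheaves $R^i\pi_!f_y^*\cG$ are constant for all $i$, $n$ and $\Lambda$. Here $\cG$ is any sheaf of leading term type in case (A), and any $\Lambda_C$ with $C$ of valuation type in case (B).
\item For each $f_j$ not involving $x$, the element $f_j(y)$ is either $0$ or a unit times a power of $\epsilon$.
\end{enumerate}

\subsection{Statement of the theorem}
Given polynomials $h_1,\dots,h_t\in\bZ[y]$, we call $y\in\cO^d$ and $y'\in\cO'^d$ \emph{companions} if $h_j(y)$ and $h_j(y')$ have the same leading term for every $j$.

\begin{theorem}\label{thm.main}
There are an integer $N\geq 1$ and polynomials $h_1,\dots,h_t$, depending only on $f_1,\dots,f_r$, with the following properties. Let $p\nmid N$, and let $\cO,\cO'$ be valuation rings over $k$.
\begin{enumerate}
\item Every $y\in\cO^d$ has a companion in $\cO'^d$.
\item Companions $y,y'$ are the fibers at $0$ and $1$ of a steady point in a family of kind \textup{(A)}. In particular, for all $i$, $n$ and all $\cG$ of leading term type, there is a $\Gal(\bar k/k)$-equivariant isomorphism
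\[
H^i_c(\bA^{nm}_{\bar k},f_y^*\cG)\cong H^i_c(\bA^{nm}_{\bar k},f_{y'}^*\cG).
\]
\item If $k=\overline{\mathbb F}_p$, every point of $k[[\epsilon]]^d$ is the special fiber of a steady point in the family \textup{(B)}. In particular, for every $y\in\cO^d$ there is $y_{\mathbb C}\in\mathbb C[[\epsilon]]^d$ such that
\[
H^i_c(f_y^{-1}C,\Lambda)\cong H^i_c(f_{y_{\mathbb C}}^{-1}C,\Lambda)
\]
for all $i$, $n$, $\Lambda$ and all $C$ of valuation type.
\end{enumerate}
Any finite set of polynomials can be added to the $h_j$, at the cost of enlarging $N$.
\end{theorem}

The proof is given in section \ref{sec.pf}.

\begin{corollary}\label{cor.jets}
Let $X$ be a separated scheme of finite type over $\bZ$. There is an integer $N$ such that for $p\nmid N$ and all $n$, the Galois modules $H^i_c(X_{n,\bar k},\Lambda)$ are the same for all valuation rings $\cO$ over $k$. Here $X_n$ is the Greenberg scheme with $k$-points $X(\cO/\epsilon^n)$. For $k=\overline{\mathbb F}_p$ these groups agree with those of the complex jet scheme $X(\mathbb C[\epsilon]/\epsilon^n)$.
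\end{corollary}
\begin{proof}
Choose a finite affine cover of $X$ and embed all its members in one $\bA^m$. The schemes $X_n$ in a family are obtained by gluing. Filter $X_n$ according to the first member of the cover containing the reduction modulo $\epsilon$. Each difference is defined by conditions $\val f_j\geq n$ and $\val f_j\geq1$, for a fixed finite list of polynomials. Apply the theorem with $d=0$, and then Lemma \ref{lem.const}.
\end{proof}

\section{Affine Springer fibers}

\subsection{Definition of $X^v_\Sigma$}
Let $G$ be a split reductive group over $\bZ$ with maximal torus $T$, and let $Q$ be a standard parabolic subgroup. Let $V$ be a representation of $G$ on a free $\bZ$-module of finite rank, and $V'$ a $Q$-stable direct summand. Let $\mathbf P\subset G(\cO)$ and $\mathbf L\subset V(\cO)$ be the preimages of $Q$ and $V'$ under reduction, and let $\mathbf I\subset\mathbf P$ be the standard Iwahori subgroup. For $v\in V(\cO)$ put
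\[
X^v=\{g\in G(F)/\mathbf P:g^{-1}v\in\mathbf L\}.
\]
Taking $V=\mathfrak g$ and $V'=\operatorname{Lie}Q$ gives the usual affine Springer fibers.

The $\mathbf I$-orbits on $G(F)/\mathbf P$ are indexed by a set that does not depend on $\cO$. For a finite subset $\Sigma$ that is closed in the Bruhat order, let $X^v_\Sigma$ be the part of $X^v$ lying in the corresponding orbits. It is a perfect projective variety, and $H^i(X^v)$ means $\varprojlim H^i(X^v_\Sigma)$.

\subsection{Comparison of cohomology}

\begin{theorem}\label{thm.asf}
There are an integer $N$ and polynomials $h_1,\dots,h_t$ on $V$, depending only on $G,Q,V,V'$, with the following properties. Let $p\nmid N$, and let $\cO,\cO'$ be valuation rings over $k$.
\begin{enumerate}
\item Every $v\in V(\cO)$ has a companion $v'\in V(\cO')$. For every such companion there are Galois equivariant isomorphisms of graded rings
\[
H^*(X^v_{\Sigma,\bar k},\Lambda)\cong H^*(X^{v'}_{\Sigma,\bar k},\Lambda),
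\]
compatible with enlarging $\Sigma$.
\item If $k=\overline{\mathbb F}_p$, there is $v_{\mathbb C}\in V(\mathbb C[[\epsilon]])$ such that these rings are isomorphic to $H^*(X^{v_{\mathbb C}}_\Sigma,\Lambda)$, for all $\Lambda$ and compatibly with $\Sigma$. In particular the Betti numbers of $X^v_\Sigma$ do not depend on $\ell$.
\item If moreover $V=\mathfrak g$ and $v$ is regular semisimple, then $v'$ and $v_{\mathbb C}$ can be chosen regular semisimple, with the same root valuation datum as $v$.
\end{enumerate}
\end{theorem}

The proof is given in section \ref{sec.pfasf}. Note that (1) has content even when $\cO=\cO'$. It then says that the cohomology of $X^v$ depends only on the leading terms of finitely many polynomials in $v$.

\section{Behavior of cohomology under change of variables}

\subsection{Set-up for this section}
Fix a family of either kind. Let $P$ be an affine scheme \'etale over $\bA^m_{\cO(R_0)}$. We call the resulting $m$ functions the coordinates on $P$. For $x\in P(\cO(R))$ and $v\in\epsilon\cO(R)^m$, we write $x+v$ for the unique point congruent to $x$ whose coordinates are shifted by $v$.

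Let $\psi:P\to\bA^m_{\cO(R_0)}$ be another morphism, with Jacobian matrix $J$. We make three assumptions.
\begin{enumerate}
\item[(a)] $\det J$ is a unit times $\epsilon^e$.
\item[(b)] $\psi$ maps $P_\infty$ isomorphically onto a locally closed subscheme $B$ of $\bL_\infty^m$.
\item[(c)] $P_1$ is normal. (In case (A), we mean that it is the perfection of a normal variety.)
\end{enumerate}

\subsection{The direct image of the constant sheaf}

\begin{lemma}\label{lem.change}
Let $n>2e$. Then $B$ is the preimage of a locally closed subscheme $B_n\subset\bL_n^m$. Each fiber of $\psi_n:P_n\to B_n$ lies in one fiber of $P_n\to P_1$, and
\[
R\psi_{n!}\Lambda\cong\Lambda(-e)[-2e].
\]
\end{lemma}
\begin{proof}
By (a) there is a matrix $J'$ of functions on $P$ with $JJ'=J'J=\epsilon^e$. Put $M=n-e$, so that $M>e$. For $x\in P(\cO(R))$ we have a Taylor expansion
\[
\psi(x+v)=\psi(x)+J_xv+q(v),
\]
where $q$ is a power series with no terms of degree less than $2$. For $b\in\cO(R)^m$, the equation $\psi(x+\epsilon^Mv)=\psi(x)+\epsilon^nb$ is equivalent to
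\[
v+\epsilon^{-n}J'_x\,q(\epsilon^Mv)=J_x'b.
\]
The second term on the left is a power series in $v$ divisible by $\epsilon^{M-e}$, so successive approximation gives a solution. Hence $B$ is the preimage of $B_n=\sigma^{-1}(B)$.

Suppose that $\psi(x')\equiv\psi(x)$ modulo $\epsilon^n$. By what we just proved and the injectivity in (b), we have $x'=x+\epsilon^Mv$ for some $v$. Since $2M\geq n$, a point of this form satisfies the congruence exactly when $J_xv\equiv0$ modulo $\epsilon^e$. Let $H$ be the kernel of $J$ on $\bL_e^m$, a group scheme over $P_n$. The map $\psi^{-1}\sigma$ gives a section of $\psi_n$, and we have shown that $P_n\to B_n$ is the pullback of $H\to P_n$ along this section. So it suffices to compute the direct image for $H\to P_n$.

Let $H'$ be the kernel of $J'$ on $\bL_e^m$. At a field-valued point of $P_n$, Smith normal form shows that $H$ and $H'$ are affine spaces of dimensions $e$ and $me-e$. Their direct images with compact support are therefore shifts of sheaves $\mathcal H$ and $\mathcal H'$ whose stalks are free of rank one.

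The homomorphism $J:\bL_e^m\to H'$ has kernel $H$, and $v\mapsto\epsilon^{-e}J'\sigma(v)$ is a section of it. Thus $\bL_e^m\times_S P_n\cong H\times_{P_n}H'$ as schemes over $P_n$. The K\"unneth formula gives
\[
\mathcal H\otimes\mathcal H'\cong\Lambda(-me).
\]
It follows that all specialization maps of $\mathcal H$ are isomorphisms, so $\mathcal H$ is lisse. At each generic point of $P_n$, Smith normal form over the residue field gives $\mathcal H\cong\Lambda(-e)$. By (c) and \eqref{eq.triv} the scheme $P_n$ is normal, so this isomorphism extends over $P_n$.
\end{proof}

\subsection{Sets on which a polynomial is small}

\begin{lemma}\label{lem.small}
Let $K$ be an algebraically closed test algebra field and $\Delta,j\geq1$. Suppose $g\in\cO(K)[x_1,\dots,x_m]$ has degree at most $\Delta$ and has a coefficient of valuation less than $c_0$. Then the admissible set $\{x:\val g(x)\geq c_0+m\Delta j\}$ has codimension at least $j$.
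\end{lemma}
\begin{proof}
For $m=0$ the set is empty. Otherwise write $g=\sum g_ix_m^i$, and choose $g_i$ with a coefficient of valuation less than $c_0$. Put $c_1=c_0+(m-1)\Delta j$. By induction the locus $\val g_i\geq c_1$ has codimension at least $j$.

Fix $x_1,\dots,x_{m-1}$ outside that locus. Suppose there were $\Delta+1$ values of $x_m$, distinct modulo $\epsilon^j$, with $\val g\geq c_1+\Delta j$. Lagrange interpolation would give $\val g_i\geq c_1$, a contradiction. So the possible $x_m$ lie in finitely many classes modulo $\epsilon^j$.
\end{proof}

\section{Monomial charts}

\subsection{Toroidalization}
Let $Y\subset\bA^d_{\mathbb Q}$ be an integral closed subvariety, and put $X=\bA^m\times Y$. Let $Z\subset X$ be the zero set of the product of those $f_j$ that do not vanish identically on $X$.

We apply the theorem of Abramovich, Denef and Karu \cite[Theorem 1.1]{ADK} to $X\to Y$ and $Z$. It gives projective birational morphisms $X'\to X$ and $Y'\to Y$ with $X',Y'$ smooth, a compatible morphism $\phi:X'\to Y'$, and strict normal crossings divisors $D\subset X'$ and $E\subset Y'$, with the following properties.
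\begin{enumerate}
\item $D$ contains the preimages of $Z$ and of $E$.
\item $X'\setminus D\to X$ is an open immersion.
\item $\phi$ is toroidal. In particular $\phi^*\Omega^1_{Y'}(\log E)\to\Omega^1_{X'}(\log D)$ is injective, and its cokernel $\Omega$ is locally free of rank $m$.
\end{enumerate}
The induced map $\mu:X'\to\bA^m\times Y'$ is projective and birational. By (2) and Zariski's main theorem it is an open immersion on $X'\setminus D$.

\begin{lemma}\label{lem.ideal}
The map $\mu$ is the blow-up of an ideal $\fa$ whose pullback to $X'$ defines a divisor with support exactly $D$. For $y\in Y'\setminus E$, the ideal $\fa$ does not vanish identically on $\bA^m\times\{y\}$. Each $f_j$ not involving $x$ is either zero or invertible on $Y'\setminus E$.
\end{lemma}
\begin{proof}
Take a $\mu$-ample divisor $A$ and put $D_0=\mu^*\mu_*A-A$. This divisor is exceptional, hence supported on $D$, and it is effective by the negativity lemma \cite[Lemma 3.39]{KM}. For large $a$ the divisor $-(aD_0+D)$ is $\mu$-ample. Choose a multiple $D_1$ of $aD_0+D$ such that $-D_1$ is $\mu$-very ample, and put $\fa=\mu_*\cO_{X'}(-D_1)$. Then $\fa$ pulls back to $\cO_{X'}(-D_1)$. The map from $X'$ to the blow-up of $\fa$ is a birational closed immersion, hence an isomorphism.

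By (3), the divisor $D$ has relative normal crossings over $Y'\setminus E$. Its fibers there have dimension less than $m$, so they do not map onto $\bA^m$. Since the zero set of $\fa$ is $\mu(D)$, this proves the second assertion. It also shows that $X'\setminus D$ maps onto $Y'\setminus E$, and then (1) gives the third.
\end{proof}

\subsection{Choice of charts}\label{sub.charts}
Cover $Y'$ by finitely many affine open sets $\cU$, each with \'etale coordinates $t_1,t_2,\dots$ such that $E$ is given by $t_1\cdots t_b=0$. Cover each $\phi^{-1}(\cU)$ by finitely many affine open sets $\cV$, each with \'etale coordinates $z_1,z_2,\dots$ such that $D$ is given by $z_1\cdots z_a=0$. Put both covers in some order. A \emph{monomial} on $\cV$ is a unit times a product of powers of $z_1,\dots,z_a$, and similarly on $\cU$. Taking the charts small enough, we arrange the following.
\begin{enumerate}
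\item For $j\le b$ we have $\phi^*t_j=w_j\prod_i z_i^{a_{ij}}$, with $w_j$ a unit.
\item Each $f_j$ is zero or a monomial on $\cV$. If it does not involve $x$, it is zero or a monomial on $\cU$.
\item On $\cV$ the ideal $\fa$ is generated by $\prod_{i\le a}z_i^{c_i}$, with all $c_i>0$.
\item Some $m$ of the forms $dz_1/z_1,\dots,dz_a/z_a,dz_{a+1},\dots$ give a basis of $\Omega$, and $dx_1\wedge\dots\wedge dx_m$ is a monomial times their exterior product.
\end{enumerate}
The last assertion holds because $\mu$ is an open immersion away from $D$.

Embed $Y'$ in $Y\times\mathbb P^q$. We may assume that each $\cU$ is the locus where one homogeneous polynomial is non-zero. Choose a dense principal open subset $Y_0\subset Y$ over which $Y'\to Y$ is an isomorphism and $E$ is empty. Shrink it so that $Y_0\to\mathbb P^q$ is given by polynomials $g_0,\dots,g_q$ without common zero.

We begin with $Y=\bA^d_{\mathbb Q}$, repeat the construction for each component of $Y\setminus Y_0$, and continue. The process stops after finitely many steps. Choose $N$ so that all these objects and their stated properties extend over $\bZ[1/N]$, and so that the sets $Y_0$ cover $\bA^d_{\bZ[1/N]}$. From now on we work over this ring.

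\subsection{The type of a parameter}
For $\kappa\in\mathbb N^b$, let $\cU^\kappa$ be the subscheme of $\cU\times\mathbb G_m^b$ over $\bZ[1/N][\epsilon]$ defined by
\[
t_j=\epsilon^{\kappa_j}\eta_j\qquad(j\le b),
\]
where the $\eta_j$ are the coordinates on $\mathbb G_m^b$. It has \'etale coordinates $\eta_1,\dots,\eta_b,t_{b+1},\dots$. Its fiber $\overline{\cU}^\kappa$ at $\epsilon=0$ depends only on which $\kappa_j$ vanish.

Let $y\in\cO^d$. Take the first $Y$ for which $y\in Y_0(F)$. By properness $y$ lifts to $Y'(\cO)$. Take the first chart $\cU$ containing the reduction of the lift. Then $y$ comes from a unique point of $\cU^\kappa(\cO)$, for a unique $\kappa$. The \emph{type} of $y$ consists of $Y$, $\cU$, $\kappa$ and the reduction of that point in $\overline{\cU}^\kappa(k)$.

\begin{lemma}\label{lem.type}
There are polynomials $h_1,\dots,h_t\in\bZ[y]$ whose leading terms determine the type of $y$.
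\end{lemma}
\begin{proof}
The equations of the varieties $Y$ and the functions defining their open subsets $Y_0$ determine which $Y$ is chosen. The leading terms of the $y_i$ and the $g_i(y)$ determine the reduction in $Y'(k)$, and hence $\cU$. On $\cU$ each $t_j$ is a quotient of two homogeneous polynomials, with denominator invertible on $\cU$. Substituting the $g_i$ into these gives two polynomials in $y$ whose leading terms determine that of $t_j$. Take all the polynomials mentioned and clear denominators.
\end{proof}

\subsection{The schemes $\cV^\nu$}\label{sub.V}
For $\nu\in\mathbb N^a$ define $\cV^\nu\subset\cV\times\mathbb G_m^a$ in the same way, by the equations $z_i=\epsilon^{\nu_i}\xi_i$. If $\sum_ia_{ij}\nu_i=\kappa_j$ for all $j\le b$, then $\phi$ and the formulas $\eta_j=w_j\prod\xi_i^{a_{ij}}$ define a morphism
\begin{equation}\label{eq.log}
\cV^\nu\to\cU^\kappa.
\end{equation}
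Match $d\xi_i/\xi_i$ with $dz_i/z_i$, and $d\eta_j/\eta_j$ with $dt_j/t_j$. Then the differential of \eqref{eq.log} is the pullback of the logarithmic differential of $\phi$. So \eqref{eq.log} is smooth of relative dimension $m$, and \ref{sub.charts}(4) provides relative \'etale coordinates.

Let $\cV^\nu_\circ$ be the closed subset of the fiber of $\cV^\nu$ at $\epsilon=0$ consisting of the points that do not lie over a chart preceding $\cV$. As $\nu$ varies, only finitely many morphisms $\cV^\nu_\circ\to\overline{\cU}^\kappa$ occur.

After enlarging $N$, we partition each $\overline{\cU}^\kappa$ into finitely many locally closed \emph{strata}, smooth over $\bZ[1/N]$, with the following property. For every $\ell$, the direct images with compact support of $\Lambda$ under these morphisms are lisse on each stratum, away from $\ell$. This is standard (compare \cite[\S3]{KaL}). Over the generic point of a prospective stratum, cut the fiber into smooth varieties and compactify them with normal crossings boundary. Then spread out and use noetherian induction.

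\section{Proof of Theorem \ref{thm.main}}\label{sec.pf}

\subsection{A criterion for steadiness}

\begin{proposition}\label{prop.steady}
Let $y\in\cU^\kappa(\cO(R_0))$, with reduction $\bar y:S\to\overline{\cU}^\kappa$. In case \textup{(A)} assume that $\bar y$ comes from a $k$-point. In case \textup{(B)} assume that $\bar y$ factors through a stratum. Then the image of $y$ in $\cO(R_0)^d$ is steady.
\end{proposition}
\begin{proof}
The second condition for steadiness follows from \ref{sub.charts}(2). For the first, fix $n$ and $\cG$, and put $\cF=f_y^*\cG$. We use the same letter for its pullback to $\bL^m_{n'}$ when $n'\geq n$. Passing from $n$ to $n'$ changes $R\pi_!\cF$ by a twist and a shift. So it is enough to show, for some $n'$, that $R^i\pi_!(\bL^m_{n'},\cF)$ is constant for $i\geq2m(n'-n)$.

\emph{Step 1: removing a small set.}
Evaluating generators of $\fa$ at $y$ gives finitely many polynomials in $\cO(R_0)[x]$. We write $\val\fa(x)$ for the minimum of their valuations at $x$. At each geometric point of $S$, the generic point of $y$ lies outside $E$, so one of these polynomials is non-zero by Lemma \ref{lem.ideal}.

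The loci in $S$ where all their coefficients are divisible by $\epsilon^c$ are therefore closed, decreasing in $c$, and have empty intersection. One of them is thus empty. By Lemma \ref{lem.small} we can choose $c$ so that the closed admissible set $\{\val\fa\geq c\}$ has codimension at least $mn+1$ in every fiber over $S$.

For $n'\geq c$, the direct images of $\cF$ from this set vanish in degrees greater than $2m(n'-n)-2$. Removing the set thus has no effect in the degrees we need. Its complement is filtered by the locally closed sets
\[
Z_\gamma=\{\val\fa=\gamma\},\qquad 0\le\gamma<c.
\]
By Lemma \ref{lem.const} it suffices to treat each $Z_\gamma$.

\emph{Step 2: lifting to the charts.}
We regard $Z_\gamma$ as the subscheme of $\bL_\infty^m$ whose $R$-points are those $x$ for which $\fa$ generates the ideal $\epsilon^\gamma\cO(R)$. By the universal property of the blow-up, such a point $(x,y)$ lifts uniquely to $x'\in X'(\cO(R))$.

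Fix a chart $\cV$ and $\nu\in\mathbb N^a$ with $\sum c_i\nu_i=\gamma$. There are finitely many such pairs. Let $B\subset Z_\gamma$ be defined by two conditions: the reduction of $x'$ lies in $\cV$, and each $z_i(x')$ is a unit times $\epsilon^{\nu_i}$. This is a locally closed subscheme. Its underlying set is open in $Z_\gamma$. Indeed $\sum c_i\val z_i(x')=\gamma$ with all $c_i>0$, so on geometric points the second condition amounts to $\val z_i(x')\le\nu_i$ for all $i$.

Let $B_\circ\subset B$ be the closed subset where the reduction of $x'$ lies in no earlier chart. The sets $B_\circ$ are the successive differences of a finite filtration of $Z_\gamma$. So it suffices to treat each non-empty $B_\circ$.

\emph{Step 3: changing variables.}
Since $B$ is non-empty, we have $\sum_ia_{ij}\nu_i=\kappa_j$. Let $P$ be the fiber of \eqref{eq.log} over $y$, and let $\psi:P\to\bA^m_{\cO(R_0)}$ be induced by $\mu$. We check the hypotheses of Lemma \ref{lem.change}.

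By \ref{sub.V}, the scheme $P$ is smooth and has \'etale coordinates. Its reduction is smooth over $S$, which gives (c). Every monomial on $\cV$ becomes a unit times a power of $\epsilon$ on $P$, so \ref{sub.charts}(4) gives (a). The map $x\mapsto(x',(\epsilon^{-\nu_i}z_i(x'))_i)$ is inverse to $\psi:P_\infty\to B$, which gives (b).

Take $n'\geq\max(n,c)$ greater than $2e$ for all the finitely many $P$ that occur. Then all the sets above are $n'$-admissible. Let $P_\circ\subset P_1$ be the pullback of $\cV^\nu_\circ$ along $\bar y$. Its preimage in $P_\infty$ corresponds to $B_\circ$.

By \ref{sub.charts}(2), each $f_j$ is zero on $P$ or has constant valuation there. In the latter case its leading digit is the value, at the reduction, of a function on $\cV\times\mathbb G_m^a$. Hence $\psi^*\cF$ is pulled back from a sheaf $\cF_1$ on $P_1$. By Lemma \ref{lem.change}, the projection formula and \eqref{eq.triv},
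\[
R\pi_!(B_{\circ,n'},\cF)\cong R\pi_!(P_\circ,\cF_1)
\]
up to a twist and a shift.

In case (A), the pair $(P_\circ,\cF_1)$ is obtained by base change from $k$, because $\bar y$ comes from a $k$-point. In case (B), the sheaf $\cF_1$ is $0$ or $\Lambda$, and $\bar y$ factors through a stratum. In both cases the base change theorem shows that the right side has constant cohomology sheaves.
\end{proof}

\subsection{End of the proof}
Take the $h_j$ of Lemma \ref{lem.type}, together with any further polynomials that may have been prescribed.

To prove (2), let $y,y'$ be companions. They have the same type, so they come from points of the same $\cU^\kappa$ with the same reduction. Join $\cO$ to $\cO'$ as in Lemma \ref{lem.ring}. For each \'etale coordinate on $\cU^\kappa$, interpolate its digits at the two points linearly in $s$. The resulting elements of $\cO(R_0)$ have constant reduction. By Hensel's lemma they are the coordinates of a unique point of $\cU^\kappa(\cO(R_0))$ with the given constant reduction. This point specializes to $y$ and $y'$, and it is steady by Proposition \ref{prop.steady}.

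To prove (1), repeat the constructions of the previous section with the $h_j$ in place of the $f_j$, enlarging $N$ accordingly. Then $y$ comes from a point of one of the new schemes $\cU^\kappa$. By smoothness its reduction lifts to a point of $\cU^\kappa(\cO')$, and we let $y'$ be the image of that point. Each $h_j$ is zero or a monomial on $\cU$, so its leading term depends only on the reduction in $\overline{\cU}^\kappa$. Hence $y'$ is a companion of $y$.

To prove (3), let $y\in\cU^\kappa(k[[\epsilon]])$. Strata are smooth over $\bZ[1/N]$, so the reduction of $y$ lifts to a $\bW(k)$-point of its stratum. Lift the \'etale coordinates of $y$ to elements of $\bW(k)[[\epsilon]]$ whose constant terms are the coordinates of this point. Hensel's lemma gives a point of $\cU^\kappa(\bW(k)[[\epsilon]])$ lifting $y$, and it is steady by Proposition \ref{prop.steady}. An embedding $\bW(k)\to\mathbb C$ now gives $y_{\mathbb C}$. For general $\cO$, first use (1) and (2) to pass to $k[[\epsilon]]$. \qed

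\section{Proof of Theorem \ref{thm.asf}}\label{sec.pfasf}

\subsection{The polynomials}
Put $m=|\Phi|/2$, where $\Phi$ is the root system. For each positive system in $\Phi$, the corresponding maximal unipotent subgroup $U$ is identified with $\bA^m$ by an ordered product of root subgroups, with coordinates $x_\alpha$. Choose a basis of $V$ consisting of weight vectors and containing a basis of $V'$. Choose representatives in $G(\bZ)$ for the elements of $W$.

Our list $f_j(x,v)$ consists of the $x_\alpha$ together with the coordinates of $x^{-1}v$, for $x\in U$, in each $W$-translate of the chosen basis. Here $U$ runs through its finitely many possibilities. We apply Theorem \ref{thm.main} to this list, with $v$ as the parameter.

\subsection{Proof of (1) and (2)}
Let $v\in V(\cO(R_0))$ be steady. By the appendix, the flag varieties of the fibers form a family $\Fl$ over $S$, in which the cells $C_w$ with $w\in\Sigma$ filter a proper $S$-scheme. The condition $g^{-1}v\in\mathbf L$ is closed. So we obtain a proper $S$-scheme $X^v_\Sigma$, filtered by its intersections with the $C_w$.

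Fix a minimal coset representative $w$ in the extended affine Weyl group, with lift $\dot w\in G(F(R_0))$. The gradients of the positive affine roots made negative by $w^{-1}$ lie in a common positive system. Let $U$ be the corresponding group, and put
\[
\mathbf U=U(F)\cap\mathbf I,\qquad \mathbf U'=\mathbf U\cap\dot w\mathbf P\dot w^{-1}.
\]
Each of these groups is defined by inequalities $\val x_\alpha\geq a_\alpha$, with $a_\alpha\geq0$. Take $n$ larger than all the bounds that occur here and below, and let $\mathbf U_n,\mathbf U'_n$ be the truncations of level $n$.

The parametrization in Lemma \ref{lem.cells} gives a section of the orbit map $\mathbf U\to C_w$. Hence $\mathbf U_n\cong C_w\times_S\mathbf U'_n$, and $\mathbf U_n'$ is an affine space over $S$. The preimage of $X^v\cap C_w$ in $\mathbf U_n$ is given by $x^{-1}v\in\dot w\mathbf L$. In one of our bases, this is a system of lower bounds for the valuations of the coordinates of $x^{-1}v$.

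The preimage is therefore $f_v^{-1}C$ for some $C$ of valuation type. Since $v$ is steady, $X^v\cap C_w$ has constant direct images with compact support. By Lemma \ref{lem.const}, all the sheaves $R^i\pi_*\Lambda$ for $X^v_\Sigma$ are constant.

Cup products and restrictions to smaller $\Sigma$ are morphisms between these sheaves. They commute with the identifications of stalks. Proper base change and Theorem \ref{thm.main} now give (1) and (2).

\subsection{Proof of (3)}
Put $l=|W|$. We may assume that $l$ divides $N$. Let $\zeta\in\cO$ be a primitive $l$-th root of unity, and let $\tau$ be the automorphism of $F(\epsilon^{1/l})$ that multiplies $\epsilon^{1/l}$ by $\zeta$. Let $\mathfrak t=\operatorname{Lie}T$. The element $v$ has the same image in $\mathfrak t/W$ as some
\[
u=\sum_{j=0}^{l-1}u_j\epsilon^{j/l},\qquad u_j\in\mathfrak t(\cO).
\]
As in \cite{GKM}, its datum is the orbit of $(w,r)$, where $w\tau(u)=u$ and $r(\alpha)=\val\alpha(u)$. In terms of the $u_j$, these conditions read
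\[
\zeta^jwu_j=u_j\quad\text{for all }j,\qquad r(\alpha)=\min_j\bigl(\val\alpha(u_j)+j/l\bigr).
\]

Enlarge the set of parameters to $(v,u_0,\dots,u_{l-1},\zeta,\varpi)$, where $\varpi$ takes the value $\epsilon$. Add the following polynomials to the list $f_j$:
\begin{enumerate}
\item $\varpi$, and the $l$-th cyclotomic polynomial in $\zeta$;
\item the $\alpha(u_j)$, and the coordinates of $\zeta^jwu_j-u_j$ for all $w\in W$;
\item the equations saying that $v$ and $\sum u_jz^j$ have the same invariants modulo $z^l-\varpi$.
\end{enumerate}
Include $\zeta$ and the earlier polynomials $h_j(v)$ among those that define companions.

The valuations of the added polynomials are constant along a steady point. So in every fiber $\varpi$ is a uniformizer, and the displayed formulas, with $\varpi$ in place of $\epsilon$, give the same pair $(w,r)$. The datum does not depend on the choice of uniformizer. It is defined relative to $\zeta$, which has the same reduction for $\cO$ and $\cO'$. For $v_{\mathbb C}$ we choose the embedding $\bW(k)\to\mathbb C$ so that $\zeta$ goes to $\exp(2\pi i/l)$. \qed

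\section{Appendix. Flag varieties in families}

In case (B) the results below are classical. In case (A) with $\theta=[s]$, the families of affine flag varieties are Bando's \cite{Ban}. We give the arguments for general $\theta$.

\subsection{Lattices}

\begin{lemma}
The functor of finite projective $\cO(R)$-modules $L$ with $\epsilon^h\cO(R)^r\subset L\subset\cO(R)^r$ is represented by a perfect scheme that is proper over $S$.
\end{lemma}
\begin{proof}
Let $L_0=(\bW(R)[\epsilon]/\epsilon^h)^r$. The endomorphism $\rho=p-\epsilon\theta$ of this free $\bW(R)$-module has determinant $p^{hr}$ and cokernel $(\cO(R)/\epsilon^h)^r$. Submodules $L$ in the stated range thus correspond to $\epsilon$-stable $\bW(R)$-modules $L^\sharp$ with $\rho L_0\subset L^\sharp\subset L_0$. They have the same quotient $M=\cO(R)^r/L=L_0/L^\sharp$.

We claim that $L$ is finite projective over $\cO(R)$ exactly when $L^\sharp$ is finite projective over $\bW(R)$. Each condition says that $M$ is pseudo-coherent and of Tor dimension at most $1$ over the ring in question. Since $\cO(R)/\epsilon^h$ has a finite free resolution over both rings, pseudo-coherence is the same for both.

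Tor dimension is then tested at maximal ideals, and for both rings these correspond to the maximal ideals of $R$. Let $K$ be the residue field at one of them. The complexes
\[
M\otimes^L_{\bW(R)}\bW(K)\qquad\text{and}\qquad M\otimes^L_{\cO(R)}\cO(K)
\]
agree, both being $M\otimes^L_{\cO(R)/\epsilon^h}\cO(K)/\epsilon^h$. They have torsion cohomology over the discrete valuation rings $\bW(K)$ and $\cO(K)$. Either Tor condition therefore says that this complex is concentrated in degree $0$. This proves the claim.

Bhatt and Scholze \cite[Theorem 1.1]{BS} show that projective $\bW(R)$-lattices between $p^{hr}L_0$ and $L_0$ are represented by the perfection of a projective variety. The conditions $\rho L_0\subset L^\sharp$ and $\epsilon L^\sharp\subset L^\sharp$ are closed in its product with $S$.
\end{proof}

Let $\Fl(R)$ classify $G$-torsors on $\cO(R)$ with a trivialization over $F(R)$ and a reduction to $Q$ modulo $\epsilon$. This is the \'etale sheaf $G(F)/\mathbf P$. Embed $G$ in some $GL_r$. The quotient $GL_r/G$ is affine.

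A lattice gives a $GL_r$-torsor, together with a section over $F(R)$ of its quotient by $G$. The lattice comes from a $G$-torsor exactly when this section is integral, and that is a closed condition on digits. This treats $Q=G$, and the general case is a $G/Q$-bundle over it. So $\Fl$ is an increasing union of proper $S$-schemes.

\subsection{Cells}
For an affine root $\beta=\alpha+j$ put $x_\beta(t)=x_\alpha(\epsilon^jt)$, where $x_\alpha$ now denotes the root homomorphism. Write a minimal coset representative $w$ as a reduced word $s_1\cdots s_q\omega$. Here $s_i$ is the reflection in a simple affine root $\beta_i$, and $\omega$ has length zero.

\begin{lemma}\label{lem.cells}
The map
\[
(t_1,\dots,t_q)\mapsto x_{\beta_1}([t_1])\dot s_1\cdots x_{\beta_q}([t_q])\dot s_q\dot\omega\,\mathbf P
\]
is an isomorphism from $\bA^q_S$ onto a locally closed subscheme $C_w$ of $\Fl$. Its fibers are the $\mathbf I$-orbits of $w$. If $\Sigma$ is finite and closed in the Bruhat order, then the union of the $C_w$ with $w\in\Sigma$ is closed.
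\end{lemma}
\begin{proof}
We use the fact that a proper morphism of perfect schemes which is bijective on geometric points is an isomorphism.

First work in the flag scheme for $\mathbf I$. Since Teichm\"uller representatives are multiplicative, the usual identity in $SL_2$ glues the maps
\[
t\mapsto x_{\beta_i}([t])\dot s_i\qquad\text{and}\qquad t\mapsto x_{-\beta_i}(\pm[t])
\]
into a closed immersion of $\mathbb P^1_S$. Its image $\mathbb P_i$ is stable under $\mathbf I$, as one checks on geometric points. The chains $(g_1,\dots,g_q)$ with $g_0=1$ and $g_{i-1}^{-1}g_i\in\mathbb P_i$ form a proper $S$-scheme. The open subset where consecutive terms are distinct is $\bA^q_S$, by the formula in the lemma.

The map sending a chain to $g_q\dot\omega\mathbf P$ is proper. The Bruhat decomposition in each geometric fiber shows that it maps this open subset bijectively onto the orbit of $w$, and its complement onto the union of the smaller orbits. All the assertions follow.
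\end{proof}

\end{document}
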